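\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=red]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Mn}{\mathcal M_n(\mathbb C)}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SN}{SN}
\DeclareMathOperator{\spr}{spr}

\begin{document}

\title[The Schmidt number of PPT quantum states]{On the Schmidt number of PPT quantum states -- the balanced regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bipartite quantum states with positive partial transpose (PPT), in the balanced regime where the two subsystems have the same dimension $n$. We prove that, for every $n\geq5$, such a state has Schmidt number at most $n-1$. Together with the known cases $n\leq4$, this settles in all dimensions the conjecture attributed to Sanpera, Bru{\ss} and Lewenstein. Equivalently, every $(n-1)$-positive map on the $n\times n$ matrices is decomposable. The proof turns a hypothetical counterexample into a linear space of matrices with small spectral radius, and excludes it with inequalities for traces of words of length at most four.
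\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic problem in Quantum Information Theory is to understand how much entanglement can escape the partial transposition test. States which pass this test, called PPT states, cannot be distilled \cite{HHH98}, yet they can be entangled \cite{Hor97}. A natural way of measuring their entanglement is the \emph{Schmidt number} \cite{TH00}, which counts the local dimensions that have to be entangled in order to prepare the state. On $\C^n\otimes\C^n$ it ranges from $1$, for separable states, to $n$.

Most of the work on the Schmidt number of PPT states has been devoted to examples. Linear growth in the dimension was obtained by Huber, Lami, Lancien and M\"uller-Hermes \cite{HLLM18}. Nechita \cite[Section 9]{Nec18} obtained it with shifted GUE matrices in the unbalanced regime, and raised the question of whether the PPT property restricts the values of the Schmidt number. Later constructions \cite{PV19,Car20,KG24} reached about $n/2$. Recently, Johnston and Lovitz \cite{JL26} found PPT states on $\C^n\otimes\C^n$ of Schmidt number at least $n-\lfloor\sqrt{2n-1}\rfloor$.

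Much less is known about upper bounds. In 2001, Sanpera, Bru{\ss} and Lewenstein \cite{SBL01} conjectured that no PPT state of two qutrits has Schmidt number $3$. The general form of their conjecture, as stated in \cite[Section II.B]{CMW19}, is that no PPT state on $\C^n\otimes\C^n$ has Schmidt number $n$. For $n=2$ this is the classical fact that PPT states of two qubits are separable \cite{Sto63,Wor76,HHH96}. The case $n=3$ is due to Yang, Leung and Tang \cite{YLT16}, and the case $n=4$ was settled in the very recent preprint \cite{Ququart26}. In arbitrary dimension, the conjecture has been verified for special classes, such as states invariant under partial transposition and absolutely PPT states \cite{HLLM18}, or states of operator Schmidt rank at most three \cite{CMW19}.

In this work, we prove the conjecture in all the remaining dimensions. The following statement combines our main result, Theorem \ref{thm:main}, with the cases $n\leq4$ just quoted; see also Corollaries \ref{cor:maps} and \ref{cor:channels}.

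\begin{theorem}\label{thm:intro}
For every $n\geq2$, the following hold.
\begin{itemize}
\item Every PPT state on $\C^n\otimes\C^n$ has Schmidt number at most $n-1$.
\item Every $(n-1)$-positive map $\Mn\to\Mn$ is the sum of a completely positive map and a completely copositive map.
\item Every PPT channel on $\Mn$ has a Kraus decomposition consisting of singular matrices.
\end{itemize}
\end{theorem}

The idea of the proof is as follows. A witness for Schmidt number $n$ has exactly one negative eigenvalue. This allows us to write a counterexample in terms of matrices $A_0=I,A_1,\ldots,A_r$ such that every linear combination of $A_1,\ldots,A_r$ has small spectral radius. The \emph{symmetrized} traces of words in these matrices are then at most of order $n$. On the other hand, the PPT property forces the $\ell^2$ norm of the \emph{unsymmetrized} traces of words of length four to be at least of order $n^2$. A second use of the PPT property shows that symmetrization cannot produce so much cancellation.

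The paper is organized as follows. Sections \ref{sec:multilinear} and \ref{sec:schmidt} collect the facts we need from multilinear algebra and from entanglement theory. In Section \ref{sec:witness} we put a counterexample and its witness in normal form. Section \ref{sec:words} contains the estimates on traces of words which come from the witness, and Section \ref{sec:partial} those which come from the partial transposition. The two are confronted in Section \ref{sec:main}. Finally, Section \ref{sec:maps} gives the consequences for positive maps and quantum channels.

\section{Some elements of multilinear algebra}\label{sec:multilinear}

We identify a matrix $A\in\Mn$ with the vector $|A\rangle=\sum_{i,j}A_{ij}\,e_i\otimes e_j$ of $\C^n\otimes\C^n$. We write $\spr(A)$ for its spectral radius and $\|A\|_p$ for its Schatten norms. The symbol $\Gamma$ denotes the transposition of the second tensor factor, and $F$ is the flip, $F(x\otimes y)=y\otimes x$. We shall use the identities
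\begin{equation}\label{eq:flip}
F(A\otimes B)=(B\otimes A)F,\qquad \Tr[(A\otimes B)F]=\Tr(AB),\qquad (|A\rangle\langle A|)^\Gamma=(A\otimes A^*)F .
\end{equation}
For the last one, note that both sides have the entry $A_{il}\overline{A_{kj}}$ in row $(i,j)$ and column $(k,l)$.

Our first tool is a classical theorem of Banach \cite{Ban38}, according to which polarization preserves the norm on Hilbert spaces.

\begin{theorem}\label{thm:banach}
Let $\tau$ be a symmetric $k$-linear form on $\C^r$ such that $|\tau(v,\ldots,v)|\leq\|v\|^k$ for all $v$, where $\|\cdot\|$ is the Euclidean norm. Then $|\tau(v_1,\ldots,v_k)|\leq\|v_1\|\cdots\|v_k\|$ for all $v_1,\ldots,v_k$.
\end{theorem}

The second one is a standard fact about operators which are positive for an indefinite inner product, see \cite{GLR05}. We include the short proof.

\begin{lemma}\label{lem:krein}
Let $T$ be an operator on $\C^n\otimes\C^n$ such that $\sigma:=TF$ is positive definite.
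\begin{enumerate}[(i)]
\item The operator $T$ has $n(n+1)/2$ positive and $n(n-1)/2$ negative eigenvalues.
\item Let $T'$ be an operator such that $T'F\geq0$, and let $f$ be a real polynomial such that $\lambda f(\lambda)\geq0$ for every eigenvalue $\lambda$ of $T$. Then $\Tr[f(T)T']\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $T=\sigma^{1/2}M\sigma^{-1/2}$, where $M=\sigma^{1/2}F\sigma^{1/2}$ is self-adjoint. By Sylvester's law, $M$ has the same inertia as $F$, which gives (i). Moreover, $Ff(T)=\sigma^{-1/2}Mf(M)\sigma^{-1/2}\geq0$. Hence $\Tr[f(T)T']=\Tr[Ff(T)\cdot T'F]$ is the trace of a product of two positive semidefinite operators.
\end{proof}

\section{The Schmidt number problem}\label{sec:schmidt}

The normalization of the trace plays no role in what follows, so we work with cones. The Schmidt rank of the vector $|A\rangle$ is the rank of the matrix $A$. For $1\leq k\leq n$, put
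$$\mathrm S_k:=\Big\{\sum_i|A_i\rangle\langle A_i|\ :\ \operatorname{rk}A_i\leq k\Big\},\qquad \mathrm{PPT}:=\{\rho\geq0\ :\ \rho^\Gamma\geq0\}.$$
These are closed convex cones; each $\mathrm S_k$ is generated by a compact set of operators of trace one. The Schmidt number $\SN(\rho)$ is the least $k$ such that $\rho\in\mathrm S_k$.

A self-adjoint operator $W$ is called \emph{$k$-block-positive} if $\langle A|W|A\rangle\geq0$ whenever $\operatorname{rk}A\leq k$. These operators form the dual cone of $\mathrm S_k$, and they are the Choi matrices of the $k$-positive maps \cite{TH00,EK00}. The dual cone of $\mathrm{PPT}$ consists of the operators $P+Q^\Gamma$ with $P,Q\geq0$. These are the Choi matrices of the \emph{decomposable} maps, that is, of the sums of a completely positive and a completely copositive map \cite{Sto82}.

We record the known cases of the conjecture. They are used in Theorem \ref{thm:intro} and Section \ref{sec:maps}, but not in the proof of Theorem \ref{thm:main}.

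\begin{theorem}\label{thm:small}
The inclusion $\mathrm{PPT}\subseteq\mathrm S_{n-1}$ holds for $n=2$ \cite{Sto63,Wor76,HHH96}, for $n=3$ \cite{YLT16}, and for $n=4$ \cite{Ququart26}.
\end{theorem}

\section{Necessary conditions -- the witness in normal form}\label{sec:witness}

We show in this section that a counterexample to the conjecture gives rise to the following object.

\begin{definition}\label{def:tuple}
An \emph{obstruction} in dimension $n$ consists of matrices $A_0=I,A_1,\ldots,A_r\in\Mn$ and weights $h_1\geq\cdots\geq h_r>0$ of sum $1$ such that
\begin{equation}\label{eq:T}
T:=\sum_{\alpha=0}^rA_\alpha\otimes A_\alpha^*\quad\text{satisfies}\quad TF>0,
\end{equation}
and
\begin{equation}\label{eq:spr}
\spr\Big(\sum_{\alpha=1}^rv_\alpha A_\alpha\Big)^2\leq\sum_{\alpha=1}^rh_\alpha|v_\alpha|^2\qquad\text{for all }v\in\C^r.
\end{equation}
\end{definition}

The count of negative eigenvalues in the next proof is well known, see \cite{Sar08,JK10}.

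\begin{proposition}\label{prop:normal}
Let $n\geq2$. If $\mathrm{PPT}\not\subseteq\mathrm S_{n-1}$, then there exists an obstruction in dimension $n$.
\end{proposition}
\begin{proof}
Let $\rho\in\mathrm{PPT}\setminus\mathrm S_{n-1}$. By separation, there is an $(n-1)$-block-positive operator $W$ with $\Tr(W\rho)<0$. After adding a small multiple of the identity to both $\rho$ and $W$, we may assume that $\rho>0$, that $\rho^\Gamma>0$, and that $\langle X|W|X\rangle>0$ for every non-zero singular matrix $X$.

Every two-dimensional subspace of $\Mn$ contains a non-zero singular matrix, because the determinant restricts to a homogeneous polynomial in two complex variables. Hence $W$ has at most one non-positive eigenvalue, and so does $\rho^{1/2}W\rho^{1/2}$. The latter operator has negative trace. After rescaling $W$, its eigenvalues are therefore
$$-1,\ h_1,\ldots,h_r,\qquad r=n^2-1,\qquad h_1\geq\cdots\geq h_r>0,\qquad\sum_\alpha h_\alpha<1 .$$
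Let $\psi_0,\ldots,\psi_r$ be corresponding orthonormal eigenvectors, and define matrices $X_\alpha$ by $|X_\alpha\rangle=\rho^{1/2}\psi_\alpha$. Then $\rho=\sum_\alpha|X_\alpha\rangle\langle X_\alpha|$, and for $X=\sum_{\alpha=0}^rv_\alpha X_\alpha$ we have
\begin{equation}\label{eq:lorentz}
\langle X|W|X\rangle=-|v_0|^2+\sum_{\alpha=1}^rh_\alpha|v_\alpha|^2 .
\end{equation}
In particular $X_0$ is invertible. Put $A_\alpha:=X_0^{-1}X_\alpha$. By \eqref{eq:flip},
$$TF=(X_0^{-1}\otimes I)\,\rho^\Gamma\,(X_0^{-1}\otimes I)^*>0 .$$
If $z$ is an eigenvalue of $\sum_{\alpha\geq1}v_\alpha A_\alpha$, then $-zX_0+\sum_{\alpha\geq1}v_\alpha X_\alpha$ is singular, and \eqref{eq:lorentz} gives $|z|^2\leq\sum_\alpha h_\alpha|v_\alpha|^2$. This is \eqref{eq:spr}. It remains true when the weights are multiplied by a common factor so as to have sum $1$.
\end{proof}

\section{Traces of words}\label{sec:words}

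We fix an obstruction from now until the end of Section \ref{sec:main}. Unless stated otherwise, Greek indices run over $\{0,\ldots,r\}$. Write $w(\alpha_1,\ldots,\alpha_k):=\Tr(A_{\alpha_1}\cdots A_{\alpha_k})$, and let $w^{\mathrm{sym}}$ be the average of $w$ over the $k!$ permutations of its arguments. We shall compare the quantities
\begin{equation}\label{eq:invariants}
\begin{gathered}
c_k:=\sum_{\alpha_1,\ldots,\alpha_k}|w(\alpha_1,\ldots,\alpha_k)|^2,\qquad
u_k:=\sum_{\alpha_1,\ldots,\alpha_k}|w^{\mathrm{sym}}(\alpha_1,\ldots,\alpha_k)|^2,\\
t_k:=\Tr T^k,\qquad
\chi:=\sum_{\alpha,\beta,\gamma,\delta}w(\alpha,\beta,\gamma,\delta)\,\overline{w(\beta,\alpha,\gamma,\delta)} .
\end{gathered}
\end{equation}
The number $\chi$ is real, as one sees by exchanging $\alpha$ and $\beta$. We also need the symmetric matrix $B:=(\Tr A_\alpha A_\beta)_{\alpha,\beta}$, which is analogous to the matrix behind Wootters' formula for two qubits \cite{Woo98}. Trace invariants under local unitaries have a long history in entanglement theory, see \cite{MGN26} for recent work. The quantities \eqref{eq:invariants} are instead invariant under simultaneous \emph{similarity} of the $A_\alpha$, as is the spectral radius.

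\begin{lemma}\label{lem:identities}
We have
$$t_1=c_1=u_1,\qquad t_2=c_2=u_2,\qquad c_3+t_3=2u_3,\qquad c_4+t_4+4\chi=6u_4 .$$
\end{lemma}
\begin{proof}
Expanding the power of $T$ gives
$$t_k=\sum w(\alpha_1,\ldots,\alpha_k)\,\overline{w(\alpha_k,\ldots,\alpha_1)} .$$
Symmetrization is an orthogonal projection, so $u_k=\sum w\,\overline{w^{\mathrm{sym}}}$. By cyclicity of the trace, $w^{\mathrm{sym}}$ is the average of $w$ over the $(k-1)!$ cyclic orders of $k$ letters. For $k\leq2$ there is only one order. For $k=3$ there are two, the given one and its reverse. For $k=4$ there are the given one, its reverse, and four others. Each of the last four is obtained by exchanging two cyclically adjacent letters, and contributes $\chi$ after a cyclic relabeling of the indices.
\end{proof}

We now use the hypothesis \eqref{eq:spr}. Put $D_\alpha:=A_\alpha/\sqrt{h_\alpha}$ for $\alpha\geq1$, and let $\tau_k$ be the symmetric $k$-linear form on $\C^r$ determined by
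$$\tau_k(v,\ldots,v)=\frac1n\Tr\Big(\sum_{\alpha=1}^rv_\alpha D_\alpha\Big)^k .$$
By \eqref{eq:spr} and Theorem \ref{thm:banach}, each $\tau_k$ has norm at most $1$. Define $m_0:=1$ and
\begin{equation}\label{eq:mk}
m_k:=\sum_{\alpha_1,\ldots,\alpha_k\geq1}h_{\alpha_1}\cdots h_{\alpha_k}\,|\tau_k(e_{\alpha_1},\ldots,e_{\alpha_k})|^2\in[0,1].
\end{equation}
Since $A_0=I$, sorting the terms of $u_k$ by the number of non-zero indices gives
\begin{equation}\label{eq:uk}
u_k=n^2\sum_{j=0}^k\binom kj m_j .
\end{equation}

\begin{lemma}\label{lem:B}
We have $\|B\|_4^4\geq2n^4m_2$.
\end{lemma}
\begin{proof}
Let $H=\operatorname{diag}(h_1,\ldots,h_r)$ and $C=H^{1/2}\big(\tau_2(e_\alpha,e_\beta)\big)_{\alpha,\beta\geq1}H^{1/2}$. The middle factor is a contraction, so $\|C\|_1\leq\Tr H=1$. The singular values $s_i$ of $C$ thus satisfy $\sum s_i\leq1$ and $\sum s_i^2=m_2$, whence $2\sum_{i<j}s_is_j\leq1-m_2$. It follows that
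$$\|C\|_4^4=m_2^2-2\sum_{i<j}s_i^2s_j^2\geq m_2^2-\tfrac12(1-m_2)^2\geq2m_2-1 .$$
The diagonal blocks of $B$, for the partition $\{0\}\cup\{1,\ldots,r\}$, are $n$ and $nC$. Removing the off-diagonal blocks does not increase a Schatten norm, so $\|B\|_4^4\geq n^4(1+\|C\|_4^4)$.
\end{proof}

The next estimate improves on $m_3\leq1$ when $m_2$ is large. It is needed only for $n=5$ and $n=6$.

\begin{lemma}\label{lem:m3}
If $m_2\geq2/3$, then $m_3\leq4m_1+2(1-m_2)$.
\end{lemma}
\begin{proof}
Write $h:=h_1$. The rows of the matrix of $\tau_2$ have Euclidean norm at most $1$. Using $2h_\alpha h_\beta\leq h_\alpha^2+h_\beta^2$, we get
$$\tfrac23\leq m_2\leq\sum_{\alpha\geq1}h_\alpha^2\leq\min\{h,\ h^2+(1-h)^2\}.$$
Therefore $h\geq\frac12+\frac1{2\sqrt3}>0.78$.

Let $a_k:=\tau_k(e_1,\ldots,e_1)$ and $\eta:=1-|a_2|^2\in[0,1]$. For $\beta\geq2$ we have $|\tau_2(e_1,e_\beta)|^2\leq\eta$. Hence $m_2\leq h^2(1-\eta)+2h(1-h)\eta+(1-h)^2$, that is,
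\begin{equation}\label{eq:m2-defect}
1-m_2\geq(1-\eta)\,2h(1-h)+\eta\,h^2 .
\end{equation}
Next, $a_k=\mathbb E\zeta^k$, where $\zeta$ is a uniformly chosen eigenvalue of $D_1$, and $|\zeta|\leq1$. By the Cauchy--Schwarz inequality,
$$|a_3-a_1a_2|=|\mathbb E\,\zeta(\zeta^2-a_2)|\leq\sqrt\eta .$$
Thus $|a_3|^2\leq(|a_1|+\sqrt\eta)^2\leq4|a_1|^2+\frac43\eta$. Since $h^3|a_1|^2\leq m_1$, we obtain
\begin{equation}\label{eq:m3-bound}
m_3\leq1-h^3+h^3|a_3|^2\leq4m_1+(1-\eta)(1-h^3)+\eta\Big(1+\frac{h^3}3\Big).
\end{equation}
For $h\in[0.78,1]$ we have $1-h^3\leq4h(1-h)$, because $h^2-3h+1\leq0$. We also have $1+h^3/3\leq2h^2$, because $2h^2-h^3/3$ is increasing on this interval and exceeds $1$ at $0.78$. Comparing \eqref{eq:m3-bound} with twice \eqref{eq:m2-defect} finishes the proof.
\end{proof}

\section{The partial transposition}\label{sec:partial}

We turn to the consequences of the hypothesis \eqref{eq:T}. By Lemma \ref{lem:krein}, the spectrum of $T$ is real. We denote by $\lambda_0$ its smallest positive eigenvalue, and by $-\nu$ its most negative one. The first consequence involves only words of length two.

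\begin{proposition}\label{prop:degree2}
We have $m_2\geq\dfrac{n-1}{n+1}$.
\end{proposition}
\begin{proof}
The $n(n+1)/2$ positive eigenvalues of $T$ have sum at least $t_1>0$. By the Cauchy--Schwarz inequality, $t_2\geq2t_1^2/(n(n+1))$. In view of Lemma \ref{lem:identities} and \eqref{eq:uk}, this reads
\[1+2m_1+m_2\geq\frac{2n}{n+1}(1+m_1)^2\geq\frac{2n}{n+1}+2m_1 .\qedhere\]
\end{proof}

Since $m_2\leq1$, this narrowly fails to be a contradiction. To see what is missing, take $n$ even, $r=1$ and $A_1=I_{n/2}\oplus(-I_{n/2})$. Then \eqref{eq:spr} holds and $m_2=1$, although $TF$ is not positive semidefinite for $n\geq4$. In this example $c_4=8n^2$ and $\|B\|_4^4=2n^4$, so it is detected by the following inequality as soon as $n>2$.

\begin{proposition}\label{prop:two-copies}
We have $c_4\geq\|B\|_4^4$.
\end{proposition}
\begin{proof}
Consider two copies of the system. Order the four tensor factors so that $T\otimes T$ becomes
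$$\widehat T=\sum_{\alpha,\beta}(A_\alpha\otimes A_\beta)\otimes(A_\alpha^*\otimes A_\beta^*)$$
on $(\C^n\otimes\C^n)\otimes(\C^n\otimes\C^n)$. In this ordering, the product of the flips of the two copies is the unitary $E$ which exchanges the left and the right pair. Thus $\Sigma:=\widehat TE$ is positive definite, being the tensor square of $TF$.

Let $F_L$ and $F_R$ be the flips acting inside the left and the right pair. Since $EF_LE=F_R$, the operator $Y:=E(F_L-F_R)$ is anti-self-adjoint. So is $\Sigma^{1/2}Y\Sigma^{1/2}$, and therefore $\Tr[(\Sigma Y)^2]\leq0$. As $\Sigma Y=\widehat T(F_L-F_R)$, this means
\begin{equation}\label{eq:two-copies}
\Tr[(\widehat TF_L)^2]+\Tr[(\widehat TF_R)^2]\leq2\Tr[\widehat TF_L\widehat TF_R].
\end{equation}
We evaluate the three terms with \eqref{eq:flip}. Since $B$ is symmetric,
$$\Tr[(\widehat TF_L)^2]=\sum_{\alpha,\beta,\gamma,\delta}B_{\alpha\delta}B_{\beta\gamma}\,\overline{B_{\alpha\gamma}}\,\overline{B_{\beta\delta}}=\Tr[(BB^*)^2]=\|B\|_4^4 .$$
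The second term in \eqref{eq:two-copies} is the complex conjugate of the first. Finally,
\[\Tr[\widehat TF_L\widehat TF_R]=\sum_{\alpha,\beta,\gamma,\delta}\Tr(A_\alpha A_\delta A_\beta A_\gamma)\,\Tr(A_\alpha^*A_\gamma^*A_\beta^*A_\delta^*)=c_4 .\qedhere\]
\end{proof}

The witness controls $u_4$ and not $c_4$. By Lemma \ref{lem:identities}, to pass from one to the other we need a lower bound on $\chi$.

\begin{proposition}\label{prop:chi}
We have $c_3\geq t_2$ and
$$\chi\geq t_3-(\nu-\lambda_0)(c_3-t_2).$$
\end{proposition}
\begin{proof}
Put $T_2:=\sum_{\gamma,\delta}A_\gamma A_\delta\otimes(A_\gamma A_\delta)^*$. Expanding the products gives
$$\Tr T_2=c_2,\qquad\Tr(TT_2)=c_3,\qquad\Tr(T^2T_2)=\chi .$$
The terms of $T_2$ with $\gamma=0$ add up to $T$. Hence, by \eqref{eq:flip}, the operator $T':=T_2-T$ satisfies
$$T'F=\sum_{\gamma\geq1}(A_\gamma\otimes I)\,TF\,(A_\gamma\otimes I)^*\geq0 ,$$
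and we have
$$\Tr T'=\sum_{\gamma\geq1}\sum_\delta|B_{\gamma\delta}|^2\geq0,\qquad\Tr(TT')=c_3-t_2,\qquad\Tr(T^2T')=\chi-t_3 .$$
Lemma \ref{lem:krein} with $f(\lambda)=\lambda$ gives $c_3\geq t_2$. The polynomial $f(\lambda)=(\lambda+\nu)(\lambda-\lambda_0)$ is non-negative at the positive eigenvalues of $T$ and non-positive at the negative ones. The same lemma then gives
$$\chi-t_3+(\nu-\lambda_0)(c_3-t_2)\geq\nu\lambda_0\Tr T'\geq0,$$
which is the second claim.
\end{proof}

\section{PPT matrices have non-maximal Schmidt number}\label{sec:main}

Proposition \ref{prop:degree2} is so close to a contradiction that it pins down the spectrum of $T$: on average, the positive eigenvalues are near $2$ and the negative ones are near $0$. This keeps the error term in Proposition \ref{prop:chi} small, and leads to the main result.

\begin{theorem}\label{thm:main}
For every $n\geq5$, every PPT matrix on $\C^n\otimes\C^n$ has Schmidt number at most $n-1$.
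\end{theorem}
\begin{proof}
Assume the contrary, and fix an obstruction given by Proposition \ref{prop:normal}. Sums over $\lambda$ below run over the eigenvalues of $T$, counted with multiplicity.

\smallskip\noindent\emph{Step 1: the spectrum of $T$.}
Put $\varepsilon:=1-m_2+2m_1\geq0$, and define $\Delta\geq0$ by
\begin{equation}\label{eq:Delta}
\Delta^2:=\sum_{\lambda>0}(\lambda-2)^2+\sum_{\lambda<0}\big(\lambda^2+4|\lambda|\big).
\end{equation}
There are $n(n+1)/2$ positive eigenvalues, so Lemma \ref{lem:identities} and \eqref{eq:uk} give
\begin{equation}\label{eq:Delta-eps}
\Delta^2=t_2-4t_1+2n(n+1)=2n-n^2\varepsilon\leq2n .
\end{equation}
Keeping only the eigenvalues $\lambda_0$ and $-\nu$ in \eqref{eq:Delta}, we find
$$\Delta^2\geq(\lambda_0-2)^2+\nu^2+4\nu=(2+\nu-\lambda_0)^2+2\nu\lambda_0 .$$
Consequently,
\begin{equation}\label{eq:nu}
\nu-\lambda_0\leq\Delta-2\qquad\text{and}\qquad1+\nu\leq\sqrt{2n+4}-1 .
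\end{equation}
Next, let $G:=-\sum_\lambda\lambda(\lambda-2)^2$. The positive eigenvalues contribute non-positive terms to $G$. For $0\leq a\leq\nu$ we have $a(a+2)^2\leq(1+\nu)(a^2+4a)$. Therefore
\begin{equation}\label{eq:G}
G\leq(1+\nu)\Delta^2 .
\end{equation}
The definition of $G$ and the inequality $\sum_\lambda\lambda^2(\lambda-2)^2\geq0$ give, respectively,
\begin{equation}\label{eq:t34}
t_3=4t_2-4t_1-G=4n^2(m_1+m_2)-G,\qquad t_4\geq4t_3-4t_2 .
\end{equation}

\smallskip\noindent\emph{Step 2: an upper bound on $c_4$.}
We combine Lemma \ref{lem:identities}, Proposition \ref{prop:chi}, the first bound in \eqref{eq:nu}, and the bound on $t_4$ in \eqref{eq:t34}. Since $c_3-t_2=2u_3-t_3-t_2$ is non-negative, we get
$$c_4=6u_4-t_4-4\chi\leq(6u_4-8t_3+4t_2)+4(\Delta-2)(2u_3-t_3-t_2).$$
By \eqref{eq:uk} and \eqref{eq:t34}, the two brackets are
\begin{align*}
6u_4-8t_3+4t_2&=n^2(10+8m_2+24m_3+6m_4)+8G,\\
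2u_3-t_3-t_2&=n^2(1+m_2+2m_3)+G .
\end{align*}
Using $m_4\leq1$, we arrive at
\begin{equation}\label{eq:c4-upper}
c_4\leq n^2\big(8+4\Delta+4\Delta m_2+8(1+\Delta)m_3\big)+4\Delta G .
\end{equation}

\smallskip\noindent\emph{Step 3: comparison with the lower bound.}
Proposition \ref{prop:two-copies} and Lemma \ref{lem:B} give $c_4\geq2n^4m_2$. Together with \eqref{eq:c4-upper} and \eqref{eq:G}, this yields
$$(n^2-2\Delta)m_2\leq4+2\Delta+4(1+\Delta)m_3+\frac{2(1+\nu)\Delta^3}{n^2}.$$
Here $n^2-2\Delta>0$ and $m_2\geq1-\varepsilon$. By \eqref{eq:Delta-eps}, the left-hand side is thus at least
$$(n^2-2\Delta)(1-\varepsilon)=n^2-2n+\Delta^2-2\Delta+2\Delta\varepsilon .$$
We conclude that
\begin{equation}\label{eq:final}
n^2-2n\leq4+4\Delta-\Delta^2-2\Delta\varepsilon+4(1+\Delta)m_3+\frac{2(1+\nu)\Delta^3}{n^2}.
\end{equation}

\smallskip\noindent\emph{Step 4: the case $n\geq7$.}
By \eqref{eq:Delta-eps} and \eqref{eq:nu}, both $\Delta$ and $1+\nu$ are at most $\sqrt{2n}$. The last term of \eqref{eq:final} is therefore at most $8$. Using $m_3\leq1$ and $\varepsilon\geq0$, we obtain
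$$35\leq n^2-2n\leq(8+8\Delta-\Delta^2)+8\leq32,$$
a contradiction.

\smallskip\noindent\emph{Step 5: the cases $n=5$ and $n=6$.}
Now \eqref{eq:nu} gives $1+\nu\leq3$. Proposition \ref{prop:degree2} gives $m_2\geq2/3$, so $m_3\leq2\varepsilon$ by Lemma \ref{lem:m3}. Substituting $\varepsilon=(2n-\Delta^2)/n^2$ in \eqref{eq:final}, the cubic terms cancel:
\begin{align*}
n^2-2n&\leq4+4\Delta-\Delta^2+\frac{(8+6\Delta)(2n-\Delta^2)+6\Delta^3}{n^2}\\
&=4+\frac{16}n+\frac{4(n+3)}n\,\Delta-\frac{n^2+8}{n^2}\,\Delta^2\\
&\leq4+\frac{16}n+\frac{4(n+3)^2}{n^2+8}.
\end{align*}
For $n=5$, this says $15\leq2468/165$, which is false since $15=2475/165$. For $n=6$, it says $24\leq463/33$, which is false as well.
\end{proof}

The inequality \eqref{eq:final} is not contradictory for $n=4$. In that dimension, Theorem \ref{thm:intro} relies on \cite{Ququart26}.

\section{Decomposable maps and PPT channels}\label{sec:maps}

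By Theorems \ref{thm:small} and \ref{thm:main}, we have $\mathrm{PPT}\subseteq\mathrm S_{n-1}$ for all $n\geq2$. We end with two reformulations, which complete the proof of Theorem \ref{thm:intro}. The first one extends to all dimensions the theorems of St{\o}rmer \cite{Sto63} for $n=2$ and of Yang, Leung and Tang \cite{YLT16} for $n=3$.

\begin{corollary}\label{cor:maps}
For every $n\geq2$, every $(n-1)$-positive map $\Mn\to\Mn$ is decomposable.
\end{corollary}
\begin{proof}
The Choi matrix of such a map lies in the dual cone of $\mathrm S_{n-1}$, and hence in the dual cone of $\mathrm{PPT}$.
\end{proof}

\begin{corollary}\label{cor:channels}
Let $n\geq2$, and let $\Phi:\Mn\to\Mn$ be completely positive and completely copositive. Then $\Phi(X)=\sum_iK_iXK_i^*$ for some singular matrices $K_i$. In particular, for every $d$ and every positive semidefinite $\rho$ on $\C^n\otimes\C^d$, the matrix $(\Phi\otimes\mathrm{id}_d)(\rho)$ has Schmidt number at most $n-1$.
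\end{corollary}
\begin{proof}
The Choi matrix $\sum_{j,l}\Phi(e_je_l^*)\otimes e_je_l^*$ is PPT. It therefore equals $\sum_i|K_i\rangle\langle K_i|$ with singular $K_i$, and these matrices are Kraus operators for $\Phi$. Each operator $K_i\otimes I_d$ maps every vector to a vector of Schmidt rank at most $n-1$.
\end{proof}

Two questions are not answered by our method. First, combining Theorem \ref{thm:intro} with \cite{JL26}, the largest Schmidt number of a PPT state on $\C^n\otimes\C^n$ lies between $n-\lfloor\sqrt{2n-1}\rfloor$ and $n-1$, and we do not determine its exact value. Second, we do not treat subsystems of different dimensions. There, the analogous bound $\SN(\rho)\leq\min(n,d)-1$ already fails on $\C^2\otimes\C^4$ \cite{Hor97}. In both situations the relevant matrices of low rank no longer form a hypersurface, so a witness may have several negative eigenvalues and Proposition \ref{prop:normal} does not apply.

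\end{document}
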